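\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amssymb,mathtools}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\T{\mathbb{T}}
\newcommand\eps{\varepsilon}
\newcommand\Div{\operatorname{div}}
\newcommand\tr{\operatorname{tr}}
\newcommand\dist{\operatorname{dist}}
\renewcommand\Re{\operatorname{Re}}

\begin{document}

\title[Curved multilinear Kakeya via a determinant inequality]{A short proof of the curved multilinear Kakeya estimate, including the endpoint}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Tao proved a multilinear Kakeya estimate for $C^2$ curved tubes with no loss in the width of the tubes, for exponents $p>\frac1{d-1}$, using heat flow on fractional Cartesian products. We give a short, self-contained proof which also covers the endpoint $p=\frac1{d-1}$, as he conjectured. The tubes are added up into a positive semi-definite matrix field with small divergence, and one applies a determinant inequality of Serre, whose proof we include. No heat flow, induction on scales or algebraic topology is needed. As a further application of the same inequality, we reprove Tao's global multilinear restriction estimate away from the endpoint.
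\end{abstract}

\maketitle

\section{Introduction}

The dimension $d\geq2$ is fixed once and for all, and $[d]\coloneqq\{1,\dots,d\}$. We write $X\lesssim Y$ or $X=O(Y)$ when $|X|\leq CY$ with $C$ depending on $d$ alone, and $X\sim Y$ when $X\lesssim Y\lesssim X$. Any further dependence of $C$ is shown by a subscript. Since the parameter $A$ below is at least $2$, a factor $A^{O(1)}$ absorbs such constants.

\subsection{Multilinear Kakeya estimates}

We start with the case of straight tubes.

\begin{theorem}[Multilinear Kakeya estimate \cite{bct}, \cite{guth}]\label{straight}
Let $A\geq2$, and let $\mathcal T_1,\dots,\mathcal T_d$ be finite families of infinite tubes of radius $\delta$ in $\R^d$. Suppose that the unit directions $n_T$ of the tubes satisfy $|\det(n_{T_1},\dots,n_{T_d})|\geq A^{-1}$ whenever $T_j\in\mathcal T_j$ for each $j$. Then for $p\geq\frac1{d-1}$,
$$\Big\|\prod_{j\in[d]}\sum_{T\in\mathcal T_j}1_T\Big\|_{L^p(\R^d)}\lesssim_A\delta^{\frac dp}\prod_{j\in[d]}\#\mathcal T_j.$$
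\end{theorem}

Bennett, Carbery and Tao \cite{bct} proved this for $p>\frac1{d-1}$ by heat flow monotonicity. Guth \cite{guth} reached the endpoint with the polynomial method and algebraic topology; see \cite{cv} for a simplification and \cite{bg} for algebraic curves. For tubes around general $C^2$ curves, induction on scales gives short proofs, but these lose a factor that is unbounded as $\delta\to0$; see \cite[\S6]{bct}, \cite{aspects}, \cite{guth-easy} and, for a recent instance, \cite{li}. Tao \cite[Theorem 1.3]{tao} removed this loss for $p>\frac1{d-1}$, and his is the only earlier proof of that result known to us. It builds a calculus of virtual integration on fractional powers of measure spaces, reduces to a perturbation of the Loomis--Whitney inequality, and combines an approximate monotonicity formula with an induction on the exponent of $\delta$.

We argue differently. Serre \cite[Theorem 2.3]{serre} showed that a compactly supported field $M$ of positive semi-definite symmetric matrices obeys
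\begin{equation}\label{serre-ineq}
\int_{\R^d}(\det M)^{\frac1{d-1}}\,dx\leq\Big(\int_{\R^d}|\Div M|\,dx\Big)^{\frac d{d-1}}
\end{equation}
(in fact with a sharp constant, which we will not need). To see why this is relevant, suppose that each family in Theorem \ref{straight} has $N$ tubes, and put
$$M\coloneqq\sum_{j\in[d]}\sum_{T\in\mathcal T_j}1_T\,n_T\otimes n_T.$$
Each summand is divergence free, because $1_T$ is constant in the direction $n_T$. If we cut $M$ off outside a large ball, divergence appears only at the ends of the tubes, and its total mass is $O(N\delta^{d-1})$. Meanwhile the Cauchy--Binet formula gives $\det M\geq A^{-2}\prod_j\sum_{T\in\mathcal T_j}1_T$. Inserting these two bounds in \eqref{serre-ineq} yields the endpoint case of Theorem \ref{straight}. Bending a tube adds to the divergence only its curvature times its indicator function, which on a bounded region again has mass $O(\delta^{d-1})$. The same computation therefore proves our main result.

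\begin{theorem}[Curved multilinear Kakeya estimate]\label{main}
Let $A\geq2$, and let $V\subset B^d(0,A)$ be open. For $j\in[d]$, let $(\Omega_j,\mu_j)$ be a finite measure space, and let $\phi_j\colon V\times\Omega_j\to\R^{d-1}$ be measurable. Assume the following for all $x\in V$ and $\omega_j\in\Omega_j$, $j\in[d]$.
\begin{itemize}
\item[(i)] (Regularity) The map $\phi_j(\cdot,\omega_j)$ is $C^2$, and its first and second derivatives have norm at most $A$.
\item[(ii)] (Submersion) The Jacobian matrix $\nabla\phi_j(x,\omega_j)$ has rank $d-1$, and its non-zero singular values lie in $[A^{-1},A]$.
\item[(iii)] (Transversality) If $n_j$ is a unit vector in the kernel of $\nabla\phi_j(x,\omega_j)$ for each $j$, then $|\det(n_1,\dots,n_d)|\geq A^{-1}$.
\end{itemize}
Put $V_{1/A}\coloneqq\{x:B^d(x,1/A)\subset V\}$. Then for all $\frac1{d-1}\leq p\leq\infty$ and $t>0$,
\begin{equation}\label{main-est}
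\Big\|\prod_{j\in[d]}\int_{\Omega_j}1_{B^{d-1}(0,t)}(\phi_j(x,\omega))\,d\mu_j(\omega)\Big\|_{L^p(V_{1/A})}\leq A^{O(1)}t^{\frac dp}\prod_{j\in[d]}\mu_j(\Omega_j).
\end{equation}
\end{theorem}

We prove \eqref{serre-ineq} in Section \ref{det-sec} and Theorem \ref{main} in Section \ref{kak-sec}. Together with two matrix facts recalled in Section \ref{notation-sec}, these sections are the entire proof.

\begin{remark}
The hypotheses are those of \cite[Theorem 1.3]{tao}. There one has $p>\frac1{d-1}$, and the right-hand side carries an extra factor $(d-1-\frac1p)^{-O(1)}$. Thus Theorem \ref{main} contains that result, and it confirms the endpoint conjecture of \cite[Remark 1.6]{tao} with no additional regularity. Taking the $\phi_j$ affine and rescaling, one also recovers all of Theorem \ref{straight}. We do not try to optimise the power of $A$.
\end{remark}

\begin{remark}
The closest earlier work is \cite{serre}. Serre presents his inequalities as non-commutative versions of the Gagliardo (or Loomis--Whitney) inequality, and applies them to gases and kinetic models. For straight tubes, the field $M$ above is essentially the mass--momentum tensor of a collisionless gas. His proof of \eqref{serre-ineq} uses optimal transport. Pham \cite{pham} gave another proof by the Alexandrov--Bakelman--Pucci method, in the form developed by Cabr\'e and Brendle (see \cite{cabre}, \cite{brendle}). Section \ref{det-sec} is a version of that argument on the torus, where there is no boundary value problem to solve. In the plane, De Philippis and Pigati \cite{dpp} have treated determinant bounds for vector fields with integrable divergence as variants of the multilinear Kakeya inequality. Our contribution is the deduction of Theorems \ref{main} and \ref{rest} from \eqref{serre-ineq}, which we have not found in the literature.
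\end{remark}

\subsection{Multilinear restriction estimates}

Given open sets $U_j\subset\R^{d-1}$ and smooth functions $h_j\colon U_j\to\R$, define the extension operators and normals
$$\mathcal E_jf(x',x_d)\coloneqq\int_{U_j}e^{2\pi i(x'\cdot\xi+x_dh_j(\xi))}f(\xi)\,d\xi,\qquad n_j(\xi)\coloneqq(-\nabla h_j(\xi),1).$$
The inequality \eqref{serre-ineq} also gives a short proof of the following result \cite[Theorem 1.7]{tao}, in which nothing is assumed about curvature.

\begin{theorem}[Multilinear restriction estimate]\label{rest}
Let $A\geq2$ and $U_j\subset B^{d-1}(0,A)$, and assume the following.
\begin{itemize}
\item[(i)] (Regularity) $|\nabla^mh_j|\leq A$ on $U_j$ for $1\leq m\leq2d+8$ and $j\in[d]$.
\item[(ii)] (Transversality) $|\det(n_1(\xi_1),\dots,n_d(\xi_d))|\geq A^{-1}$ for all $\xi_j\in U_j$.
\end{itemize}
If $\frac1{d-1}<p\leq\infty$, and each $f_j\in L^2$ vanishes outside $U_{j,1/A}\coloneqq\{\xi:B^{d-1}(\xi,1/A)\subset U_j\}$, then
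$$\Big\|\prod_{j\in[d]}\mathcal E_jf_j\Big\|_{L^{2p}(\R^d)}\leq A^{O(1)}\Big(d-1-\frac1p\Big)^{-O(1)}\prod_{j\in[d]}\|f_j\|_{L^2}.$$
\end{theorem}

The proof occupies Section \ref{rest-sec} and is not needed for Theorem \ref{main}. We attach to each wave a positive semi-definite matrix field that is almost divergence free. This gives the endpoint estimate on any union of $N$ unit cubes with a loss that is a power of $\log N$, however far apart the cubes are, and the theorem follows by summation. The argument squares the scale repeatedly, as in \cite{bct}, \cite{aspects}, and the passage through finite unions of cubes is in the spirit of the epsilon removal argument of \cite{tao-br}.

\begin{remark}
We do not obtain the endpoint of Theorem \ref{rest}. Nor do we revisit its locally averaged form \cite[Theorem 1.12]{tao}, or the oscillatory integral estimate that is deduced in \cite[\S6]{tao} from the Kakeya and restriction estimates.
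\end{remark}

\section{Notation}\label{notation-sec}

Vectors are columns, $e_1,\dots,e_d$ is the standard basis, and $v\otimes w\coloneqq vw^T$. Norms of vectors, matrices and tensors are Euclidean, and $B^D(x,r)$ is the closed ball in $\R^D$. A \emph{positive field} on $\R^d$, or on $\T^d\coloneqq\R^d/\Z^d$, is a $C^1$ function $M$ with values in the positive semi-definite symmetric $d\times d$ matrices. Its divergence is the vector field $(\Div M)_a\coloneqq\sum_b\partial_bM_{ab}$.

We use two facts about determinants. If $M,H$ are positive semi-definite, the arithmetic--geometric mean inequality for the eigenvalues of $M^{1/2}HM^{1/2}$ gives
\begin{equation}\label{amgm}
\det M\,\det H\leq\Big(\frac{\tr(MH)}d\Big)^d.
\end{equation}
If $\nu$ is a finite measure on a space $\Omega$ and $v\colon\Omega\to\R^d$ is bounded and measurable, we have the Cauchy--Binet formula
\begin{equation}\label{cb}
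\det\int_\Omega v\otimes v\,d\nu=\frac1{d!}\int_{\Omega^d}\det\big(v(\omega_1),\dots,v(\omega_d)\big)^2\,d\nu(\omega_1)\cdots d\nu(\omega_d).
\end{equation}
To see this, expand the left-hand side by linearity in each column, using the variable $\omega_k$ for the $k$-th column, and average over the permutations of $\omega_1,\dots,\omega_d$.

\section{The determinant inequality for positive fields}\label{det-sec}

We need the following textbook fact about linear elliptic equations. The proof is recalled for completeness.

\begin{lemma}[Solvability]\label{solve}
Let $M$ be a smooth, positive definite field on $\T^d$, and let $g\in C^\infty(\T^d)$ have mean zero. Then $\Div(M\nabla u)=g$ for some $u\in C^\infty(\T^d)$.
\end{lemma}

\begin{proof}
Let $X_N$ be the finite-dimensional space of real trigonometric polynomials of mean zero and degree at most $N$. The form $\int M\nabla u\cdot\nabla v$ is an inner product on $X_N$, so there is $u_N\in X_N$ with $\int M\nabla u_N\cdot\nabla v=-\int gv$ for all $v\in X_N$. Take $v=\partial^{2\alpha}u_N$ with $|\alpha|=k\geq0$, integrate by parts $k$ times, and sum in $\alpha$. The Leibniz rule and Poincar\'e's inequality give
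$$\|\nabla^{k+1}u_N\|_{L^2}^2\lesssim_{M,g,k}\Big(1+\sum_{1\leq i\leq k}\|\nabla^iu_N\|_{L^2}\Big)\|\nabla^{k+1}u_N\|_{L^2}.$$
By induction on $k$, the $u_N$ are bounded in every Sobolev space. A subsequence therefore converges in $C^\infty$, and its limit solves the equation.
\end{proof}

\begin{theorem}[Serre's inequality]\label{serre-thm}
Every compactly supported positive field $M$ on $\R^d$ obeys \eqref{serre-ineq}.
\end{theorem}

\begin{proof}
The inequality is invariant under dilations, so we may assume that $M$ is supported in $(-\frac12,\frac12)^d$. Then
$$\int\tr M=-\int x\cdot\Div M\leq\frac{\sqrt d}2\int|\Div M|.$$
After periodising, it is thus enough to show that every positive field on $\T^d$ satisfies
\begin{equation}\label{torus}
d\,\Big(\int_{\T^d}(\det M)^{\frac1{d-1}}\Big)^{\frac{d-1}d}\leq\int_{\T^d}\Big(\tr M+\frac{\sqrt d}2|\Div M|\Big).
\end{equation}
By mollifying and adding a small multiple of the identity matrix $I$, we may assume that $M$ is smooth and positive definite. Put $f\coloneqq(\det M)^{\frac1{d-1}}$, let $G$ be any smooth function with $G\geq\tr M+\frac{\sqrt d}2|\Div M|$, and set $\lambda\coloneqq\int G/\int f$. Lemma \ref{solve} provides a smooth periodic $u$ with
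$$\Div(M\nabla u)=\lambda f-G.$$

Let $\Gamma\subset\T^d$ be the compact set on which $I+\nabla^2u$ is positive semi-definite and $|\nabla u|\leq\sqrt d/2$. We claim that $x\mapsto x+\nabla u(x)$ maps $\Gamma$ onto $\T^d$. Given $y\in\R^d$, choose $x\in\R^d$ minimising $u(x)+\frac12|x-y|^2$. Then $y=x+\nabla u(x)$, and $I+\nabla^2u(x)$ is positive semi-definite. Since $u$ is periodic, $x$ is a nearest point to $y$ in $x+\Z^d$, so $|\nabla u(x)|=|x-y|\leq\sqrt d/2$. This proves the claim, and the area formula gives
\begin{equation}\label{area}
1\leq\int_\Gamma\det(I+\nabla^2u).
\end{equation}

On $\Gamma$, the equation for $u$ and the choice of $G$ give
$$\tr\big(M(I+\nabla^2u)\big)=\tr M+\lambda f-G-\Div M\cdot\nabla u\leq\lambda f.$$
As $\det M=f^{d-1}$, it follows from \eqref{amgm} that $\det(I+\nabla^2u)\leq(\lambda/d)^df$ on $\Gamma$. Hence \eqref{area} implies $1\leq(\lambda/d)^d\int f$, that is, $d\,(\int f)^{\frac{d-1}d}\leq\int G$. Taking the infimum over $G$ gives \eqref{torus}.
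\end{proof}

\section{Proof of the curved Kakeya estimate}\label{kak-sec}

We now prove Theorem \ref{main}. By homogeneity we may assume that each $\mu_j$ is a probability measure. The functions
$$m_j(x)\coloneqq\mu_j\big(\{\omega:|\phi_j(x,\omega)|\leq t\}\big)$$
are then at most $1$. Since $1/p\leq d-1$, every case of \eqref{main-est} follows from the endpoint bound
\begin{equation}\label{endpoint}
\int_{V_{1/A}}\prod_{j\in[d]}m_j^{\frac1{d-1}}\,dx\leq A^{O(1)}t^d.
\end{equation}

Choose a smooth $\chi\colon\R^d\to[0,1]$ that equals $1$ on $V_{1/A}$, has $|\nabla\chi|\lesssim A$, and is supported in a compact set $K$ with $B^d(x,\frac1{2A})\subset V$ for all $x\in K$. Choose also a smooth $\eta\colon\R^{d-1}\to[0,1]$ that equals $1$ on $B^{d-1}(0,1)$ and is supported in $B^{d-1}(0,2)$.

Fix $j$ and $\omega\in\Omega_j$ for the moment, and write $\phi\coloneqq\phi_j(\cdot,\omega)$. The cross product of the $d-1$ rows of $\nabla\phi$ is a polynomial in $\nabla\phi$ and lies in its kernel. Its length is the product of the singular values, which is at least $A^{1-d}$. Normalising it, we obtain a $C^1$ unit vector field $n=n_{j,\omega}$ on $V$, jointly measurable in $(x,\omega)$, with
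\begin{equation}\label{tangent}
(n\cdot\nabla)\phi=0,\qquad|\nabla n|\leq A^{O(1)}.
\end{equation}
To the tube $\{|\phi|\leq t\}$ we attach the positive field
$$M_{j,\omega}\coloneqq\chi\,\eta(\phi/t)\,n\otimes n,$$
extended by zero to $\R^d$.

\begin{lemma}[Divergence of one tube]\label{tube}
We have $\int_{\R^d}|\Div M_{j,\omega}|\leq A^{O(1)}t^{d-1}$.
\end{lemma}

\begin{proof}
By \eqref{tangent}, the derivative of $\eta(\phi/t)$ along $n$ vanishes, so
$$\Div M_{j,\omega}=\eta(\phi/t)\,\Div(\chi\,n\otimes n).$$
This is at most $A^{O(1)}$ in size, and it vanishes outside $S\coloneqq K\cap\{|\phi|\leq2t\}$. It remains to bound the volume of $S$.

Cover $K$ by $A^{O(1)}$ balls $B=B^d(x_0,\frac1{2A^2})$ with $x_0\in K$. Each such ball lies in $V$, and on it $|\nabla\phi-\nabla\phi(x_0)|\leq\frac1{2A}$ by (i). If $x,y\in B$ and $x-y$ is orthogonal to $n(x_0)$, then (ii) gives $|\phi(x)-\phi(y)|\geq\frac1{2A}|x-y|$. So every hyperplane orthogonal to $n(x_0)$ meets $S\cap B$ in a set of diameter at most $8At$. By Fubini's theorem $S\cap B$ has volume $O((At)^{d-1})$, and the lemma follows.
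\end{proof}

Now put
$$M\coloneqq\sum_{j\in[d]}\int_{\Omega_j}M_{j,\omega}\,d\mu_j(\omega).$$
For fixed $t$, the fields $M_{j,\omega}$ are bounded in $C^1$ uniformly in $\omega$. By dominated convergence, $M$ is a compactly supported positive field, and we may differentiate under the integral sign. Lemma \ref{tube} then gives
\begin{equation}\label{div-bound}
\int_{\R^d}|\Div M|\leq A^{O(1)}t^{d-1}.
\end{equation}

Next fix $x\in V_{1/A}$. Apply \eqref{cb} on the disjoint union of the $\Omega_j$, taking $v=n_{j,\omega}(x)$ and $d\nu=\eta(\phi_j(x,\omega)/t)\,d\mu_j(\omega)$ on $\Omega_j$. Keep only the tuples that contain one point from each $\Omega_j$; these occur in $d!$ orders. By (iii),
\begin{equation}\label{det-bound}
\det M(x)\geq A^{-2}\prod_{j\in[d]}\nu(\Omega_j)\geq A^{-2}\prod_{j\in[d]}m_j(x).
\end{equation}
Combining \eqref{det-bound}, Theorem \ref{serre-thm} and \eqref{div-bound}, we get
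$$\int_{V_{1/A}}\prod_{j\in[d]}m_j^{\frac1{d-1}}\leq A^{\frac2{d-1}}\big(A^{O(1)}t^{d-1}\big)^{\frac d{d-1}}\leq A^{O(1)}t^d.$$
This is \eqref{endpoint}, and Theorem \ref{main} is proved. \qed

\section{Proof of the restriction estimate}\label{rest-sec}

We first reduce Theorem \ref{rest} to a model case. Let $0<\eps\leq1$ be a small constant, depending only on $d$, to be fixed below. A \emph{wave in direction $e_d$} is a function
$$F(x',x_d)=\int_{B^{d-1}(0,1)}e^{i(x'\cdot\xi+x_dh(\xi))}f(\xi)\,d\xi,$$
where $h$ is real and smooth with $|\nabla^mh|\leq\eps$ on $B^{d-1}(0,2)$ for $1\leq m\leq2d+8$, and $f\in L^2$ is normalised so that $\int|F|^2\,dx'=1$. By Plancherel's theorem, this last integral does not depend on $x_d$. Waves in direction $e_j$ are defined by permuting the coordinates. It suffices to prove
\begin{equation}\label{model}
\Big\|\prod_{j\in[d]}F_j\Big\|_{L^{2p}(\R^d)}\lesssim\Big(d-1-\frac1p\Big)^{-O(1)}
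\end{equation}
whenever each $F_j$ is a wave in direction $e_j$.

Indeed, let $\kappa\coloneqq A^{-C}$ with $C=C(d)$ large. Splitting each $f_j$ into $A^{O(1)}$ pieces and using the quasi-triangle inequality, we may assume that $f_j$ is supported within $\kappa^2$ of a point $\xi_j^0\in U_{j,1/A}$. Multiplying $\mathcal E_jf_j$ by a plane wave moves the corresponding point of the $j$-th surface to the origin. Now apply the frequency map $\zeta\mapsto(\zeta\cdot n_k(\xi_k^0))_{k\in[d]}$. This map and its inverse have norm at most $A^{O(1)}$, and it makes the $j$-th surface tangent to $e_j^\perp$ at the origin. By the inverse function theorem, that surface is locally the graph of a function $g_j$ on a ball of radius $A^{-O(1)}$, with $g_j(0)=0$, $\nabla g_j(0)=0$, and derivatives up to order $2d+8$ at most $A^{O(1)}$. These exponents do not depend on $C$. Finally, dilating the frequencies by $\kappa^{-1}$ replaces $g_j$ by $\kappa^{-1}g_j(\kappa\,\cdot)$. For $C$ large, this turns $\mathcal E_jf_j$ into a multiple of a wave in direction $e_j$. All the Jacobians involved lie between $A^{-O(1)}$ and $A^{O(1)}$, so the reduction is complete.

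\subsection{The positive field of a wave}

Let $F$ be a wave in direction $e_d$; convolutions will be in the variable $x'$ only. Let $\psi$ be the probability density on $\R^{d-1}$ proportional to $(1+|x'|^2)^{-(d+3)/2}$, and put $\psi_s\coloneqq s^{1-d}\psi(\cdot/s)$. Then $\psi$ has finite third moments, and elementary estimates give
\begin{equation}\label{weights}
|\nabla^k\psi_s|\lesssim s^{-k}\psi_s\quad(k=1,2),\qquad\psi_s*\psi_R\lesssim\psi_R\quad(s\leq R).
\end{equation}

\begin{lemma}[Approximate conservation law]\label{stress}
There are a positive field $T$ and vector fields $W_{kl}$, $1\leq k,l<d$, all smooth with bounded derivatives, such that
$$T_{dd}=|F|^2,\qquad\Div T=\sum_{k,l<d}\partial_k\partial_lW_{kl},$$
and
$$|T|+|W_{kl}|\lesssim|F|^2*\psi,\qquad\big|T-|F|^2e_d\otimes e_d\big|\lesssim\eps\,|F|^2*\psi.$$
\end{lemma}

\begin{proof}
Write $\Sigma(\xi)\coloneqq(\xi,h(\xi))$ and $n(\xi)\coloneqq(-\nabla h(\xi),1)$. For a smooth function $b$ on $B^{d-1}(0,2)^2$, put
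$$\Lambda[b](x)\coloneqq\iint b(\xi,\zeta)\,e^{ix\cdot(\Sigma(\xi)-\Sigma(\zeta))}f(\xi)\overline{f(\zeta)}\,d\xi\,d\zeta.$$
Multiply $b$ by a cutoff equal to $1$ on $B^{d-1}(0,1)^2$ and apply Fourier inversion. This expresses $\Lambda[b](x)$ as
$$\iint K(y,z)F(x'-y,x_d)\overline{F(x'-z,x_d)}\,dy\,dz,$$
where $|K(y,z)|\lesssim\|b\|_{C^{2d+6}}\psi(y)\psi(z)$. By Cauchy--Schwarz,
\begin{equation}\label{symbol}
|\Lambda[b]|\lesssim\|b\|_{C^{2d+6}}\,|F|^2*\psi.
\end{equation}

Take $T\coloneqq\Re\Lambda[n(\xi)\otimes n(\zeta)]$. This equals $\Re(G\otimes\overline G)$, where $G$ is defined like $F$ with $f$ replaced by $nf$. So $T$ is a positive field with $T_{dd}=|F|^2$, and the bounds on $T$ follow from \eqref{symbol}. Next,
$$\Div T=\Re\Lambda\big[i\,n(\xi)\;n(\zeta)\cdot(\Sigma(\xi)-\Sigma(\zeta))\big].$$
By Taylor's formula,
\begin{align*}
n(\zeta)\cdot(\Sigma(\xi)-\Sigma(\zeta))&=h(\xi)-h(\zeta)-\nabla h(\zeta)\cdot(\xi-\zeta)\\
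&=\sum_{k,l<d}(\xi_k-\zeta_k)(\xi_l-\zeta_l)\,b_{kl}(\xi,\zeta)
\end{align*}
with $\|b_{kl}\|_{C^{2d+6}}\lesssim1$. Since $\partial_k\Lambda[b]=\Lambda[i(\xi_k-\zeta_k)b]$ for $k<d$, we may take $W_{kl}\coloneqq-\Re\Lambda[i\,n(\xi)\,b_{kl}]$ and use \eqref{symbol} again.
\end{proof}

For $s\geq1$ put $\rho_s\coloneqq|F|^2*\psi_s>0$ and $T_s\coloneqq T*\psi_s$. Lemma \ref{stress} and \eqref{weights} give
\begin{equation}\label{averaged}
|T_s-\rho_se_d\otimes e_d|\lesssim\eps\rho_s,\qquad|\Div T_s|\lesssim s^{-2}\rho_s,\qquad|\nabla\rho_s|\lesssim s^{-1}\rho_s.
\end{equation}
For the last bound, note that $|\partial_kT_s|\lesssim s^{-1}\rho_s$ when $k<d$, and that $\partial_d\rho_s=(\Div T_s)_d-\sum_{k<d}\partial_k(T_s)_{dk}$.

Now let $F_j$ be a wave in direction $e_j$ for each $j$. Define $\rho_{j,s}$ and $T_{j,s}$ in the same way, convolving in the variables other than $x_j$, and set
$$P_s\coloneqq\prod_{j\in[d]}\rho_{j,s}^{\frac1{d-1}}.$$
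The vector $v_j\coloneqq T_{j,s}e_j/\rho_{j,s}$ equals $e_j+O(\eps)$. By Cauchy--Schwarz, $T_{j,s}-\rho_{j,s}\,v_j\otimes v_j$ is positive semi-definite. We fix $\eps$ so small that $\det(v_1,\dots,v_d)^2\geq\frac12$. Then for all $a_1,\dots,a_d>0$,
\begin{equation}\label{wave-det}
\det\sum_{j\in[d]}a_jT_{j,s}\geq\frac12\prod_{j\in[d]}a_j\rho_{j,s}.
\end{equation}

\subsection{Two applications of the determinant inequality}

All cubes below are parallel to the axes.

\begin{lemma}[Squaring the scale]\label{square}
If $s\geq1$ and $Q$ is a cube of side $R=s^2$, then $\int_QP_s\lesssim\int_QP_R$.
\end{lemma}

\begin{proof}
By the last bound in \eqref{averaged}, $\rho_{j,R}$ is comparable to a constant $c_j>0$ on the doubled cube $2Q$. Since $\psi_R\gtrsim R^{1-d}$ at distances $O(R)$ from the origin, \eqref{weights} gives
$$\int_{2Q}\rho_{j,s}\lesssim\int_{2Q}\rho_{j,s}*\psi_R\lesssim\int_{2Q}\rho_{j,R}\sim c_jR^d.$$
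Let $M\coloneqq\chi\sum_jc_j^{-1}T_{j,s}$, where $\chi$ is a bump function on $2Q$ with $\chi=1$ on $Q$ and $|\nabla\chi|\lesssim R^{-1}$. By \eqref{averaged},
$$\int|\Div M|\lesssim(R^{-1}+s^{-2})R^d\lesssim R^{d-1}.$$
Theorem \ref{serre-thm} and \eqref{wave-det} now give $\int_QP_s\lesssim R^d\prod_jc_j^{1/(d-1)}\sim\int_QP_R$.
\end{proof}

\begin{lemma}[A few large cubes]\label{few}
If $N\geq1$ and $E$ is a union of at most $N$ cubes of side $r\geq N^2$, then $\int_EP_r\lesssim1$.
\end{lemma}

\begin{proof}
For each $j$ we will construct a positive field $M_j$ that equals $T_{j,r}$ on $E$, obeys $\int_{\R^d}|\Div M_j|\lesssim1$, and has $L^1$ norm $O(1)$ on each hyperplane orthogonal to $e_j$. Granting this, cut $\sum_jM_j$ off smoothly at a scale $R$ so large that the cutoff equals $1$ on $E$. This adds $O(R^{-1}\cdot R)$ to the $L^1$ norm of the divergence, and the lemma follows from Theorem \ref{serre-thm} and \eqref{wave-det}.

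By symmetry we may take $j=d$, and we drop this subscript. The idea is to average $T$ at a scale that grows away from $E$. Project the cubes to the $x_d$ axis, triple the resulting intervals, and let $J$ be their union. Let $s=s(x_d)$ be the convolution of $r+N^{-1}\dist(\cdot,J)$ with a smooth probability density supported in $[-\frac12,\frac12]$. Then $s=r$ near the projection of $E$, and $|s'|\leq1$. The derivative of $\dist(\cdot,J)$ has $O(N)$ jumps, each of size at most $2$, so
\begin{equation}\label{scale}
\int_\R|s''|\lesssim1.
\end{equation}
Also, treating $J$ and the components of its complement separately,
\begin{equation}\label{scale2}
\int_\R s^{-2}\lesssim Nr\cdot r^{-2}+N\int_0^\infty\Big(r+\frac uN\Big)^{-2}du\lesssim\frac{N^2}r\leq1.
\end{equation}

For $z\in\R^{d-1}$, write $x^z\coloneqq(x'-s(x_d)z,x_d)$ and $S_z\coloneqq I+s'(x_d)\,(z,0)\otimes e_d$, and define
$$M(x)\coloneqq\int_{\R^{d-1}}S_z\,T(x^z)\,S_z^T\,\psi(z)\,dz.$$
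As $\psi$ has finite third moments, this is a positive field. It equals $T_r$ on $E$, and $\int|M|\,dx'\lesssim1$ by Lemma \ref{stress}.

For any vector field $X$, the chain rule gives $\Div\big(S_zX(x^z)\big)=(\Div X)(x^z)$. Applying this to the rows of $S_zT$, we find
$$\Div\big(S_zT(x^z)S_z^T\big)=S_z(\Div T)(x^z)+s''(x_d)\,|F(x^z)|^2\,(z,0).$$
Insert $\Div T=\sum\partial_k\partial_lW_{kl}$ and integrate by parts twice in $z$, to get
$$\Div M(x)=s^{-2}\sum_{k,l<d}\int\partial_{z_k}\partial_{z_l}(\psi S_z)\,W_{kl}(x^z)\,dz+s''\int|F(x^z)|^2\,(z,0)\,\psi(z)\,dz.$$
Both $W_{kl}$ and $|F|^2$ have $L^1$ norm $O(1)$ in $x'$. Hence $\int|\Div M|\,dx'\lesssim s^{-2}+|s''|$, and \eqref{scale}, \eqref{scale2} complete the construction.
\end{proof}

\subsection{Conclusion of the argument}

Put $r_k\coloneqq2^{2^k}$ for $k\geq0$. Let $E$ be a union of $N$ dyadic cubes of side $r_0=2$, and let $E_k$ be the union of the dyadic cubes of side $r_k$ that contain them. By Lemma \ref{square},
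$$\int_{E_k}P_{r_k}\leq\int_{E_{k+1}}P_{r_k}\lesssim\int_{E_{k+1}}P_{r_{k+1}}.$$
Iterate this up to the first $k$ with $r_k\geq N^2$, and then apply Lemma \ref{few}. Since $2^k\lesssim\log(2+N)$, we obtain
\begin{equation}\label{log}
\int_EP_2\lesssim\log^{O(1)}(2+N).
\end{equation}

Let $\alpha_1\geq\alpha_2\geq\cdots$ be the numbers $\int_QP_2$, as $Q$ ranges over the dyadic cubes of side $2$, arranged in decreasing order. Put $q\coloneqq(d-1)p$ and $\theta\coloneqq1-1/q\in(0,1]$. By \eqref{log},
$$\alpha_N\lesssim N^{-1}\log^{O(1)}(2+N)\lesssim\theta^{-O(1)}N^{-1+\theta/2}.$$
The sequence $N^{-1+\theta/2}$ has $\ell^q$ norm at most $3/\theta$. This is clear for $q=\infty$, and otherwise it follows from
$$\sum_{N\geq1}N^{-(q+1)/2}\leq1+\frac2{q-1}\leq\frac3\theta.$$
Finally, $|F_j|^2\lesssim\rho_{j,2}$ by Lemma \ref{stress}, and $P_2$ is comparable to a constant on each cube of side $2$ by \eqref{averaged}. Therefore
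$$\Big\|\prod_{j\in[d]}F_j\Big\|_{L^{2p}}^{\frac2{d-1}}\lesssim\|P_2\|_{L^q}\lesssim\|(\alpha_N)\|_{\ell^q}\lesssim\theta^{-O(1)}.$$
As $(d-1)\theta=d-1-\frac1p$, this is \eqref{model}, and Theorem \ref{rest} is proved. \qed

\end{document}
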